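# Identifying probability limits, and universally measurable sets without the Baire property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that it is consistent with ZFC that no function, measurable or not, recovers the limit in probability of every convergent sequence of random variables from its sample path. Hence Simons's 1971 problem on probability limit identification functions is independent of ZFC. The same model has no measure-converging filter. We also construct in ZFC a universally measurable set without the Baire property.

## 1. Introduction

### The problems and previous results

A *probability limit identification function* (PLIF) is a map $f:\mathbb R^\omega\to\mathbb R$ such that, whenever random variables $X_n$ converge in probability to $X$, we have $f(X_0,X_1,\dots)=X$ outside a null set. No measurability is required of $f$. Simons [Si] asked whether a PLIF exists. The following was known.

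- Štěpán [St] constructed a PLIF under the continuum hypothesis (CH).
- Mokobodzki's medial limits [Me] give universally measurable PLIFs. They exist under CH, and more generally when $\operatorname{cov}(\mathrm{meager})=\mathfrak c$ [Fr, 538S].
- A free filter $\mathcal F$ on $\omega$ is *measure-converging* if $P(E_n)\to1$ always implies $\{n:x\in E_n\}\in\mathcal F$ for almost every $x$. Such a filter also gives a PLIF, and rapid filters are examples. Fremlin asks whether consistently there is no measure-converging filter [Fr, §538].
- Blackwell [Bl] proved that no PLIF is Borel.
- Larson [La] proved that consistently there is no medial limit. This does not exclude PLIFs, which need not be linear, monotone or universally measurable.

Blackwell's obstruction comes from Baire category. This suggests a second problem: can every universally measurable set have the Baire property? Counterexamples were known under additional hypotheses, such as the existence of a Luzin set or a medial limit. Larson and Shelah [LS, §1] record the consistency question as open; see [LNS] for background.

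To my knowledge both problems have remained open. We settle both.

### New results

**Theorem 1 (ZFC).** *Every nonempty perfect Polish space has a partition into meager, universally measurable sets such that each Borel probability measure is carried by countably many pieces. Every union of pieces is universally measurable, and some union of pieces does not have the Baire property.*

For $i=0,1$, let $\mathcal P_i$ be the set of Borel probability measures $\mu$ on $2^\omega$ with $\mu\{y:y_n=i\}\to1$. These two families are Borel and closed under mixtures. Every member of one is singular to every member of the other.

**Theorem 2.** *If ZFC is consistent, then so is ZFC together with the following statement.*

$(*)$ *No set $S\subseteq 2^\omega$ is conull for every measure in $\mathcal P_0$ and null for every measure in $\mathcal P_1$.*

**Corollary 3.** *Each of the following is independent of ZFC.*

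1. *There is a PLIF.*
2. *There is a measure-converging filter.*
3. *Nutz's aggregation lemma [Nu, Lemma 2.5]: if adapted càdlàg processes $Y^n$ converge in probability at each time to a càdlàg process $Y^P$, under each $P$ in a family $\mathcal P$, then one càdlàg process, adapted to the $\mathcal P$-augmented filtration, equals $Y^P$ $P$-a.s. for every $P\in\mathcal P$.*

*Proof.* All three hold under CH by the cited results. Each gives a set forbidden by $(*)$. For (1), take $S=\{y:f(y)=0\}$. For (2), take $S=\{y:\{n:y_n=0\}\in\mathcal F\}$. For (3), use the constant Borel filtration on $2^\omega$, the family $\mathcal P_0\cup\mathcal P_1$, and $Y^n_t(y)=y_n$. Take $S=\{Y_0=0\}$, where $Y$ is the aggregated process. ∎

Statement (3) is the step at which Nutz's construction of stochastic integrals uses CH. We do not decide whether his theorem on stochastic integrals itself has a ZFC proof.

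### Method

Asking what aggregation requires is in the spirit of the reverse approach to nondominated models of Liebrich, Maggis and Svindland [LMS]. They show that postulating aggregation forces a system of disjoint supports. They then obstruct aggregation with a measure that is spread diffusely across those supports [LMS, §§3.3 and 5.2, Appendix C].

Both of our constructions loosely resemble this picture. For Theorem 1 we build disjoint supports across which no measure can spread diffusely. For Theorem 2 we postulate an aggregator, which supplies a common support for $\mathcal P_0$. We then force a new measure in $\mathcal P_0$ that gives positive outer measure to the old points outside that support.

The forcing is modelled on Zapletal's hypergraph forcings [Za2], and Lemma 5 is a parametrised version of Mokobodzki's construction. The strategy of forcing a set to be non-null and then preserving this is also used in [RS]. Section 2 uses ideas of Bartoszyński and Shelah on slaloms and closed null sets (see [BJ, Ch. 2]), and ends with a classical argument on partitions into small sets (cf. [Bu]).

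## 2. Proof of Theorem 1

Every nonempty perfect Polish space contains a dense $G_\delta$ copy of $\omega^\omega$. Its complement can serve as one extra piece, so we work in $\omega^\omega$.

A *slalom* is a sequence of sets $S(n)\subseteq\omega$ with $|S(n)|\le2^n$. A function $f\in\omega^\omega$ *avoids* $S$ if $f(n)\notin S(n)$ for all but finitely many $n$. Let $\kappa$ be the least size of a family of functions such that every slalom is avoided by a member of the family. Fix such a family $\{f_\alpha:\alpha<\kappa\}$.

Clearly $\kappa\le\mathfrak c$. Also $\kappa$ is uncountable, since one function can agree infinitely often with each of countably many given functions.

**Lemma 4.** *Let $\nu$ be a Borel probability measure on $\omega^\omega$, and let $\mathcal E$ be a family of fewer than $\kappa$ many $F_\sigma$ sets. Then $\bigcup\mathcal E$ differs by a $\nu$-null set from the union of a countable subfamily.*

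*Proof.* Since $\kappa$ is uncountable, we may assume that the sets are closed. Choose a countable subunion $D$ of maximal measure. Then $\nu(E\setminus D)=0$ for all $E\in\mathcal E$. By inner regularity, it suffices to show that $K\cap\bigcup\mathcal E$ is null for each compact $K$ disjoint from $D$.

For each $n$, let $(C_{n,k})_k$ list the finite unions of basic clopen sets that have measure less than $4^{-n}$. Each $K\cap E$ is compact and null. So there is $h_E\in\omega^\omega$ with $K\cap E\subseteq C_{n,h_E(n)}$ for all $n$.

By minimality of $\kappa$, some slalom $S$ is avoided by no $h_E$. Hence
$$K\cap\bigcup\mathcal E\subseteq\limsup_n\bigcup_{k\in S(n)}C_{n,k}.$$
The $n$th union on the right has measure at most $2^{-n}$, so the Borel–Cantelli lemma applies. ∎

Put
$$E_\alpha=\{x:x(n)\ne f_\alpha(n)\text{ for all but finitely many }n\},\qquad B_\alpha=E_\alpha\setminus\bigcup_{\beta<\alpha}E_\beta .$$
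Each $E_\alpha$ is a meager $F_\sigma$ set. Each $B_\alpha$ is meager, and is universally measurable by Lemma 4.

Let $\nu$ be a Borel probability measure. The sets
$$S(n)=\{k:\nu\{x:x(n)=k\}\ge2^{-n}\}$$
form a slalom. If $f_\alpha$ avoids it, then $\nu(E_\alpha)=1$ by Borel–Cantelli. Applying this to Dirac measures shows that the $B_\alpha$ partition $\omega^\omega$.

Let $D$ be the union of the countably many $B_\alpha$ of positive $\nu$-measure. Suppose $\nu(D)<1$. Then there is a least $\alpha$ with $\nu(E_\alpha\setminus D)>0$. By Lemma 4, the set $\bigcup_{\beta<\alpha}E_\beta\setminus D$ is null. Thus $\nu(B_\alpha\setminus D)>0$, contrary to the definition of $D$. So $\nu(D)=1$, and every union of pieces is $\nu$-measurable.

Finally, choose distinct points $z_\alpha$, $\alpha<\kappa$, in a Bernstein subset of $\mathbb R$. Define $\psi=z_\alpha$ on $B_\alpha$. If every union of pieces had the Baire property, then $\psi$ would be Baire measurable, hence continuous on a dense $G_\delta$ set $H$. The analytic set $\psi[H]$ contains no perfect set, so it is countable. Then countably many meager pieces cover $H$, which is impossible. ∎

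## 3. The sampling map and parametrised means

The rest of the paper proves Theorem 2. **We assume CH in Sections 3–6.**

Identify subsets of $\omega$ with elements of $2^\omega$, with addition modulo 2. Call $y,y'\in2^\omega$ *opposite* if $y+y'$ is eventually 1.

For $a\in\omega$, let $G_a$ be the countable discrete group of all $2^a$-tuples of finite subsets of $[a,\infty)$. Put
$$T=\prod_aG_a,\qquad \Gamma=\bigoplus_aG_a,\qquad U=\prod_a\{0,\dots,2^{a+1}-1\}.$$
Let $\lambda$ be the product of the uniform measures on $U$. Then $(U,\lambda)$ is a copy of Cantor space with coin-tossing measure. A Borel set $N\subseteq T\times U$ is *negligible* if every section $N_t$ is $\lambda$-null.

Call $a$ *active* for $u\in U$ if $u_a<2^a$. Define
$$\Phi(t,u)=\sum_{a\text{ active for }u}t_a(u_a)\in2^\omega .$$
Only indices $a\le n$ contribute to coordinate $n$. Hence $\Phi$ is continuous, and it is additive in $t$.

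Let $T_0$ be the closed set of all $t$ such that, for every $a$, the sets $t_a(j)$, $j<2^a$, are pairwise disjoint. For $t\in T_0$, dominated convergence gives
$$\lambda\{u:\Phi(t,u)_n=1\}\le\sum_a2^{-a-1}\,\mathbf 1\Big[n\in\bigcup_jt_a(j)\Big]\longrightarrow0 .$$
Therefore, in every model of ZFC,
$$\Phi(t,\cdot)_*\lambda\in\mathcal P_0\qquad\text{for all }t\in T_0. \tag{1}$$

A tuple $b=(b_0,\dots,b_{2^a})$ is *admissible* if $a\le b_0<\dots<b_{2^a}$. For admissible $b$, let $e_{a,b}\in\Gamma$ have $a$th coordinate $([b_j,b_{j+1}))_{j<2^a}$ and all other coordinates zero. For other tuples put $e_{a,b}=0$. For admissible $b$,
$$\Phi(t+e_{a,b},u)=\begin{cases}\Phi(t,u)&\text{if $a$ is inactive},\\ \Phi(t,u)+[b_j,b_{j+1})&\text{if $a$ is active and }j=u_a.\end{cases}\tag{2}$$

A *mean* is a linear functional $m$ on $\ell^\infty$ with $\liminf\le m\le\limsup$. For a bounded function $F$ on $\omega^k$, put
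$$m^k(F)=m\big(b_0\mapsto m(b_1\mapsto\cdots m(b_{k-1}\mapsto F(b))\cdots)\big).$$
We also regard $m^k$ as a finitely additive probability, and write $m^{[a]}=m^{2^a+1}$. The admissible tuples have $m^{[a]}$-measure one. The marginal of $m^{[a]}$ on $(b_j,b_{j+1})$ is $m^2$.

**Lemma 5.** *There are means $(m_t)_{t\in T}$ with the following property. Let $k\ge1$ and $\gamma\in\Gamma$, and let $f_b:T\times U\to[0,1]$ be Borel for each $b\in\omega^k$. Then*
$$F(t,u)=m^k_{t+\gamma}(b\mapsto f_b(t,u))$$
*agrees with a Borel function outside a negligible set, and for every $t$,*
$$\int F(t,u)\,d\lambda(u)=m^k_{t+\gamma}\Big(b\mapsto\int f_b(t,u)\,d\lambda(u)\Big).$$
*In particular, if the $f_b$ do not depend on $u$, then $F$ is a Borel function of $t$.*

*Proof.* It suffices to treat $k=1$ and $\gamma=0$. The general case follows by induction on $k$ and translation in $t$. The last assertion follows by integrating the Borel version of $F$.

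Fix an enumeration of the countable set $\Delta$ of finitely supported rational probability vectors on $\omega$. For $c,d\in\Delta^\omega$, write $c\preceq d$ if, for every $l$, all but finitely many $c_j$ are rational convex combinations of $\{d_i:i\ge l\}$. This relation is transitive. If $c\preceq d$, $x\in\ell^\infty$ and $\langle d_j,x\rangle$ converges, then $\langle c_j,x\rangle$ converges to the same limit.

By CH, enumerate all sequences of Borel functions $T\times U\to[0,1]$ as $(f^\alpha)_{\alpha<\omega_1}$. We construct Borel maps $c^\alpha:T\to\Delta^\omega$ such that, for each $t$:

- $c^0_j(t)$ is the unit mass at $j$;
- $c^\alpha(t)\preceq c^\beta(t)$ whenever $\beta<\alpha$;
- $\langle c_j^{\alpha+1}(t),f^\alpha(t,u)\rangle$ converges for almost every $u$.

*Successor step.* Let $K_j(t)$ be the rational convex hull of $\{c_i^\alpha(t):i\ge j\}$. Let
$$\rho_j(t)=\inf_{c\in K_j(t)}\|\langle c,f^\alpha(t,\cdot)\rangle\|_{L^2(\lambda)}^2.$$
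Choose the first $c\in K_j(t)$ whose value is less than $\rho_j(t)+2^{-j}$, and call the resulting element of $L^2(\lambda)$ $h_j$. The numbers $\rho_j$ are nondecreasing and bounded. For $i\le j$, the parallelogram law gives
$$\|h_i-h_j\|_2^2\le2(\rho_j-\rho_i)+2^{2-i}.$$
So $(h_j)$ is Cauchy. Successively choose the least indices $j_0<j_1<\cdots$ with $\sup_{j\ge j_l}\|h_j-h_{j_l}\|_2\le2^{-l}$. This subsequence converges almost everywhere. Its coefficient vectors form $c^{\alpha+1}(t)$. All these choices are Borel in $t$.

*Limit step.* Take $\alpha_l\uparrow\alpha$. Let $c_j^\alpha(t)$ be the first element of $\Delta$ that lies, for every $l\le j$, in the rational convex hull of $\{c_i^{\alpha_l}(t):i\ge j\}$. All sufficiently late terms of $c^{\alpha_j}(t)$ qualify, so such an element exists.

Now define $m_t(x)=\lim_j\langle c_j^\alpha(t),x\rangle$, using any $\alpha$ for which the limit exists. There is such an $\alpha$, because all sequences of constant functions with values in $[0,1]$ were enumerated. The value does not depend on $\alpha$, and $m_t$ is a mean.

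For $f=f^\alpha$, the set where $\langle c_j^{\alpha+1}(t),f(t,u)\rangle$ diverges is negligible, and the limit is Borel elsewhere. Dominated convergence gives the integral identity. ∎

Fix such a family $(m_t)$.

## 4. The ideal

A point $t\in T$ is *recurrent* for a set $B\subseteq T$ if
$$\limsup_{a\to\infty}m^{[a]}_{t+\gamma}\{b:t+e_{a,b}\in B\}=1\qquad\text{for every }\gamma\in\Gamma .$$
For Borel $B$, the set of such $t$ is Borel by Lemma 5.

Call a Borel set $B$ *thin* if none of its points is recurrent for $B$. Let $I$ be the $\sigma$-ideal generated by the thin sets. Since the definition quantifies over all $\gamma$, the ideal $I$ is $\Gamma$-invariant. Recurrence is monotone in $B$, so for every Borel $B$,
$$\{t\in B:t\text{ is not recurrent for }B\}\text{ is thin}.\tag{3}$$

**Lemma 6.** *Let $Y\subseteq T$ carry a Polish topology finer than the one inherited from $T$. Suppose that:*

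- *for each $\gamma\in\Gamma$, the set $Y\cap(Y+\gamma)$ is open in $Y$, and translation by $\gamma$ is a homeomorphism of it;*
- *comeager many points of $Y$ are recurrent for each of their neighbourhoods in $Y$.*

*Then no nonempty open subset of $Y$ belongs to $I$.*

*Proof.* Suppose that a nonempty open $Z\subseteq Y$ is covered by thin sets $B_n$. There are open sets $O_n\subseteq Y$ and a meager $K\subseteq Y$ such that $B_n$ and $O_n$ agree on $Y\setminus K$ for every $n$.

By the hypotheses, some $t\in Z$ is recurrent for all its neighbourhoods and satisfies $(t+\Gamma)\cap K=\emptyset$. Choose $n$ with $t\in B_n$. Then $t\in O_n$ and $O_n\cap(t+\Gamma)\subseteq B_n$. So $t$ is recurrent for $B_n$, a contradiction. ∎

The lemma applies to $Y=T_0$ with its product topology. Indeed, comeager many $t\in T_0$ have $t_a=0$ for infinitely many $a$. For all large such $a$, every $t+e_{a,b}$ lies in a prescribed neighbourhood of $t$ in $T_0$. Hence $T_0\notin I$.

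Let $Q$ be the set of Borel subsets of $T$ that are not in $I$, ordered by inclusion. We will force with $Q$ below $T_0$.

## 5. Good pairs

Fix a countable $M\prec H_\theta$, with $\theta$ large, that contains $(m_t)_{t\in T}$. Let $\mathcal B$ be the countable algebra of Borel subsets of $T\times U$ that belong to $M$. Let $\tau$ be the topology generated by $\mathcal B$.

Each $B\in\mathcal B$ is clopen in some Polish topology that refines the original topology and has the same Borel sets [Ke, 13.1]. By elementarity this topology can be taken in $M$, and it then has a countable base contained in $\mathcal B$. So $\tau$ is the join of these countably many topologies, and is Polish [Ke, 13.3].

Call $(t,u)$ *good* if:

- **(G1)** $t\in\bigcup(D\cap M)$ for every dense $D\subseteq Q$ in $M$;
- **(G2)** $(t,u)$ lies in no negligible set in $\mathcal B$.

By (G1), $t$ avoids every Borel set in $I\cap M$.

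The set $X$ of good pairs is Borel and is $G_\delta$ in $\tau$. So $(X,\tau)$ is Polish. The group $\Gamma$ acts on it by homeomorphisms, by translating the first coordinate. We give each section $X^u=\{t:(t,u)\in X\}$ the Polish topology induced by $\tau$.

### Existence

For Borel $B\subseteq T\times U$, consider the Borel sets $E\subseteq U$ such that
$$\{t:\lambda(B_t\setminus E)>0\}\in I.$$
They are closed under countable intersections, so one of them is smallest modulo null sets. Call it $\pi B$. We take the choice function $\pi$ in $M$. Note that $\pi(p\times U)$ is conull for every $p\in Q$.

Recall that $u$ is *random over $M$* if it avoids every Borel null set in $M$.

**Lemma 7.** *If $B\in\mathcal B$ and $u\in\pi B$ is random over $M$, then $(t,u)\in X\cap B$ for some $t$.*

*Proof.* The following hold modulo null sets.

(a) $\pi(\bigcup_nB_n)=\bigcup_n\pi B_n$.

(b) $\pi N=\emptyset$ for negligible $N$, and $\pi B\subseteq C$ if $C$ is Borel and $B\subseteq T\times C$.

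(c) If $D\subseteq Q$ is dense, then $\pi B=\bigcup_n\pi(B\cap(d_n\times U))$ for some sequence $d_n\in D$.

The first two are immediate. For (c), take a union $E$ of the stated form with maximal measure. It almost contains $\pi(B\cap(d\times U))$ for every $d\in D$. If $\{t:\lambda(B_t\setminus E)>0\}$ were not in $I$, it would contain some $d\in D$, contradicting that inclusion.

By (a), (c), elementarity and the randomness of $u$, we can build $B=B_0\supseteq B_1\supseteq\cdots$ in $\mathcal B$, with $u\in\pi B_n$, meeting the following countably many requirements:

- for every dense $D\in M$, some $B_n$ lies in $d\times U$ for some $d\in D\cap M$;
- for every countable Borel partition of $T\times U$ in $M$, some $B_n$ lies in one cell.

By (b), each $B_n$ is nonempty. Choose $z_n\in B_n$. Each of the Polish topologies used to generate $\tau$ has a complete metric in $M$, and countable Borel partitions in $M$ of arbitrarily small mesh. So $(z_n)$ converges in each of these topologies. The limit $z$ is always the same, since they all refine the original topology. Each $B_n$ is closed in one of them, so $z\in\bigcap_nB_n$.

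Apply (b) to partitions into two cells. It shows that $z$ avoids every negligible set in $\mathcal B$, and that $z\in T\times C$ for every clopen $C\ni u$. Hence $z=(t,u)$ for some $t$, and this pair is good. ∎

### Recurrence

**Lemma 8.** *Let $t\in X^u$, let $O$ be a neighbourhood of $t$ in $X^u$, and let $\gamma\in\Gamma$ and $\varepsilon>0$. Then*
$$m_{t+\gamma}^{[a]}\{b:t+e_{a,b}\in O\}>1-\varepsilon$$
*for infinitely many active $a$, and also for infinitely many inactive $a$.*

*Proof.* Since $X^u$ is $\Gamma$-invariant, it suffices to fix $B\in\mathcal B$ containing $(t,u)$ and prove the corresponding assertion for $R_a(t,u)$, where
$$R_a(s,v)=m_{s+\gamma}^{[a]}\{b:(s+e_{a,b},v)\in B\}.$$
By Lemma 5, there are Borel functions $g_a$ that agree with $R_a$ outside one negligible set $N$. Choose $(g_a)_a$ and $N$ in $M$.

For clopen $C\subseteq U$ and $n\in\omega$, let
$$W_{C,n}=\{s:\lambda(B_s\triangle C)<2^{-n}\}.$$
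Let $H$ be the Borel set of points that are recurrent for every $W_{C,n}$ containing them. Then $H\in M$, and $T\setminus H\in I$ by (3). Thus $t\in H$.

Fix $s\in H$. For each $n$, choose $C_n$ with $s\in W_{C_n,n}$. Then choose $a_0<a_1<\cdots$ such that
$$m_{s+\gamma}^{[a_n]}\{b:s+e_{a_n,b}\in W_{C_n,n}\}>1-2^{-n}.$$
By Lemma 5,
$$\int_{B_s}\big(1-R_{a_n}(s,v)\big)\,d\lambda(v)=m_{s+\gamma}^{[a_n]}\big(b\mapsto\lambda(B_s\setminus B_{s+e_{a_n,b}})\big)\le3\cdot2^{-n}.$$
So $g_{a_n}(s,v)\to1$ for almost every $v\in B_s$. By independence, almost every $v$ has infinitely many active $a_n$ and infinitely many inactive $a_n$.

Let $N'$ be the set of $(s,v)\in B\cap(H\times U)$ at which $g_a(s,v)$ fails to have a subsequence tending to 1 along active indices, or fails to have one along inactive indices. This set is Borel and belongs to $M$. We have just shown that it is negligible. By (G2), $(t,u)\notin N\cup N'$, which proves the lemma. ∎

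The inactive indices let a condition decide the whole sample $\Phi(t,u)$.

**Lemma 9.** *If $B\in\mathcal B$ and $(t,u)\in X\cap B$, then*
$$Z(B,t,u)=\{s:(s,u)\in X\cap B\text{ and }\Phi(s,u)=\Phi(t,u)\}$$
*belongs to $Q$.*

*Proof.* This set is Borel. It is a nonempty open subset of the closed subspace
$$Y=\{s\in X^u:\Phi(s,u)=\Phi(t,u)\}$$
of $X^u$. For $\gamma\in\Gamma$, the set $Y\cap(Y+\gamma)$ equals $Y$ if $\Phi(\gamma,u)=0$, and is empty otherwise. By (2) and Lemma 8 for inactive indices, every point of $Y$ is recurrent for each of its neighbourhoods in $Y$. Apply Lemma 6. ∎

The active indices produce opposite samples.

**Lemma 10.** *If $p\in Q\cap M$ and $u$ is random over $M$, then there are $t^0,t^1\in p\cap X^u$ such that $\Phi(t^0,u)$ and $\Phi(t^1,u)$ are opposite.*

*Proof.* The set $p\cap X^u$ is clopen in $X^u$, and is nonempty by Lemma 7. Fix a point $t$ in it and a complete compatible metric $d$ on $X^u$. Put $m=m_t$.

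For $s\in p\cap(t+\Gamma)$ and $n\in\omega$, let $R(s,n)$ be the set of pairs $k<l$ for which some $s'\in p\cap(t+\Gamma)$ satisfies
$$d(s,s')<2^{-n}\qquad\text{and}\qquad\Phi(s',u)=\Phi(s,u)+[k,l).$$
Apply Lemma 8 at $s$, with $\gamma=s+t$, along active indices. By (2) and the marginal property of $m^{[a]}$, we get $m^2(R(s,n))=1$. Consequently the set
$$L(s,n)=\{k:m\{l:(k,l)\in R(s,n)\}>0\}$$
has $m$-measure one.

Put $s_0=s_1=t$ and choose $k_0\in L(s_0,0)$. Suppose that $s_n$, $s_{n+1}$ and $k_n\in L(s_n,n)$ are given. A set of positive $m$-measure meets every set of $m$-measure one. So we can choose
$$k_{n+1}\in L(s_{n+1},n+1)\quad\text{with}\quad(k_n,k_{n+1})\in R(s_n,n).$$
Let $s_{n+2}$ witness the second relation. Then $d(s_n,s_{n+2})<2^{-n}$, and by induction
$$\Phi(s_n,u)+\Phi(s_{n+1},u)=[k_0,k_n).$$
The even and odd subsequences converge to points $t^0,t^1\in p\cap X^u$. Since $k_n\to\infty$, continuity gives $\Phi(t^0,u)+\Phi(t^1,u)=[k_0,\infty)$. ∎

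## 6. The forcing

### Results used

The following facts hold for the forcing of Borel sets positive for any $\sigma$-ideal on a Polish space [Za1, §§2.1–2.3].

**(F1)** $Q$ adds a point $\dot t$ such that each condition forces $\dot t$ into its own reinterpretation. If $Q$ is proper, then for every name $\dot x$ for a point of a Polish space, densely many conditions force $\dot x=F(\dot t)$ for some ground-model Borel function $F$.

A *null code* is a sequence $f$ of clopen subsets of $U$ with $\lambda(f(l))\le2^{-l}$. Every null set is contained in $\limsup_lf(l)$ for some null code $f$. Write $f\sqsubseteq_nu$ if $u\notin f(l)$ for all $l\ge n$.

A forcing *preserves randoms* if it has the following property. Suppose that:

- $M\prec H_\theta$ is countable and contains the forcing, and $u$ is random over $M$;
- $M$ contains names $\dot f_i$ for null codes and null codes $f_i^*$, for $i<k$;
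- $M$ contains a decreasing sequence $(p_n)$ of conditions with $p_n\Vdash\dot f_i{\restriction}n=f_i^*{\restriction}n$ for all $i<k$.

Then some $M$-generic $q\le p_0$ forces that $u$ is random over $M[\dot G]$, and that $f_i^*\sqsubseteq_nu$ implies $\dot f_i\sqsubseteq_nu$ for all $i$ and $n$.

This is the standard notion of preserving $\sqsubseteq^{\mathrm{random}}$. We use its iteration theorem; see [Go, §§5–6] or [BJ, §§6.1 and 6.3].

**(F2)** A countable support iteration of proper forcings that preserve randoms is proper and preserves randoms.

A forcing that preserves randoms keeps every non-null set $E$ non-null. Indeed, given a condition and a name for a null code covering $E$, put both in $M$ and apply the definition to some $u\in E$ that is random over $M$.

### Properties of $Q$

**Proposition 11.** *$Q$ is proper and preserves randoms. The same holds below $T_0$.*

*Proof.* A model $M$ containing the forcing contains, by elementarity, a family of means that defines it. So Section 5 applies to $M$.

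Every condition $Z=Z(B,t,u)$ is $M$-generic. Indeed, for dense $D\in M$, (G1) gives $Z\subseteq\bigcup(D\cap M)$. Since $I$ is a $\sigma$-ideal, each condition below $Z$ is compatible with a member of $D\cap M$. Lemmas 7 and 9, applied to $B=p\times U$, give such a $Z$ below every $p\in Q\cap M$. Thus $Q$ is proper.

Next, $Z(B,t,u)$ forces that $u$ is random over $M[\dot G]$. Let $\dot f\in M$ name a null code. By (F1) and $M$-genericity, a generic filter containing $Z$ contains a condition in $M$ that forces $\dot f=F(\dot t)$, for some Borel $F\in M$ with values in the null codes. The set
$$\{(s,v):v\in\limsup_lF(s)(l)\}$$
is negligible and belongs to $M$. By (G2), it contains no pair $(s,u)$ with $s\in Z$. This is a $\Pi^1_1$ statement, so it persists in the extension and applies to $\dot t$.

Finally, let $u,\dot f_i,f_i^*,p_n$ be as in the definition. Working in $M$, choose $p_n'\le p_n$ and Borel maps $F_i^n$ into the null codes such that $p_n'\Vdash\dot f_i=F_i^n(\dot t)$. Put
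$$B^n=\{(s,v):s\in p_n'\text{ and }v\notin F_i^n(s)(l)\text{ for all }i<k,\ l\ge n\}.$$
Then $\lambda(\pi B^n)\ge1-k2^{1-n}$. So $\bigcup_n\pi B^n$ is a conull set in $M$, and $u\in\pi B^n$ for some $n$.

By Lemma 7, there is $t$ with $(t,u)\in X\cap B^n$. The condition $q=Z(B^n,t,u)\le p_n$ is $M$-generic and forces $u$ to be random over $M[\dot G]$. It also forces $\dot f_i(l)=f_i^*(l)$ for $l<n$, and $u\notin\dot f_i(l)$ for $l\ge n$. Hence $q$ is as required. ∎

**Proposition 12.** *Suppose $A\subseteq2^\omega$ contains no opposite pair. Let $C=2^\omega\setminus A$, computed in the ground model. Then $T_0$ forces that*
$$\{u\in U:\Phi(\dot t,u)\in\check C\}$$
*is not $\lambda$-null.*

*Proof.* Otherwise, by (F1), there are $p\le T_0$ and a negligible $N$ such that $p$ forces this set to be contained in $N_{\dot t}$. Take $M$ as in Section 5 with $p,N\in M$, and take $u$ random over $M$.

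At least one of the two opposite samples from Lemma 10 is outside $A$. So there is $t\in p\cap X^u$ with $y=\Phi(t,u)\in C$.

By Lemma 9, $Z(p\times U,t,u)$ is a condition below $p$. It forces $\Phi(\dot t,u)=y\in\check C$. By (G2), it also forces $u\notin N_{\dot t}$. This contradicts the choice of $p$. ∎

## 7. Proof of Theorem 2

Start with a model $V$ of GCH. Form a countable support iteration $(\mathbb P_\alpha)_{\alpha\le\omega_2}$. At each stage, choose means as in Lemma 5 and force with the resulting $Q$ below $T_0$. Under CH, this forcing is proper and has size $\aleph_1$.

We use the following standard facts about such iterations [Sh, Ch. III; Go].

- $\mathbb P_{\omega_2}$ is proper and has the $\aleph_2$-chain condition.
- CH holds in $V[G_\alpha]$ for every $\alpha<\omega_2$. In particular, the construction can be continued at every stage.
- If $\operatorname{cf}\delta=\omega_1$, then each real of $V[G_\delta]$ appears at an earlier stage.
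- Over $V[G_\alpha]$, the remaining forcing is equivalent to the countable support iteration of the remaining iterands.

Suppose that $(*)$ fails in the final model $V[G]$, with witness $S$. Put
$$A=\{y\in S:y+w\notin S\text{ for every $w$ that is eventually }1\}.$$
Then $A$ contains no opposite pair. There are only countably many such $w$, and translation by each of them maps $\mathcal P_0$ into $\mathcal P_1$. Therefore
$$A\text{ is conull for every measure in }\mathcal P_0.\tag{4}$$

We claim that $A\cap V[G_\delta]\in V[G_\delta]$ for some $\delta<\omega_2$. Fix a name $\dot A$ for $A$. For each $\alpha<\omega_2$, choose $\aleph_1$ many $\mathbb P_\alpha$-names that are forced to enumerate $2^\omega\cap V[G_\alpha]$. For each of these names, choose a maximal antichain of $\mathbb P_{\omega_2}$ deciding its membership in $\dot A$. By the chain condition, all the antichains chosen for $\alpha$ lie in some $\mathbb P_{h(\alpha)}$ with $h(\alpha)<\omega_2$. Any $\delta<\omega_2$ of cofinality $\omega_1$ that is closed under $h$ satisfies the claim.

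Apply Proposition 12 in $V[G_\delta]$ to the set $A\cap V[G_\delta]$. Let $t\in T_0$ be the generic point added at stage $\delta$. In $V[G_{\delta+1}]$, the set
$$E=\{u\in U:\Phi(t,u)\in(2^\omega\cap V[G_\delta])\setminus A\}$$
is non-null. By Proposition 11 and (F2), it remains non-null in $V[G]$.

By (1), the measure $\Phi(t,\cdot)_*\lambda$ belongs to $\mathcal P_0$. So (4) says that $\Phi(t,u)\in A$ for almost every $u$. But $\Phi(t,u)\notin A$ for every $u\in E$. This contradiction proves $(*)$ in $V[G]$. ∎
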